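# Strong uniqueness of the Ricci flow from open manifolds of nonnegative complex sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cabezas-Rivas and Wilking constructed a complete Ricci flow from every complete manifold of nonnegative complex sectional curvature. We prove that it is the only complete Ricci flow with its initial metric. We assume no upper curvature bound and no noncollapsing, and the competing flow need only be smooth and complete. In particular, every complete three-manifold of nonnegative sectional curvature has a unique complete Ricci flow. The proof rests on a general uniqueness theorem for flows with $|\mathrm{Rm}|\le A^2(1+d)^2/t$, where $d$ is the distance to a base point.

## 1. Introduction

Manifolds are connected and have dimension $n\ge2$. Ricci flows on $[0,T]$ are smooth up to $t=0$, and a flow is *complete* if every time slice is complete. We write $K^{\mathbb C}\ge0$ for nonnegative complex sectional curvature. This condition follows from nonnegative curvature operator and implies $\sec\ge0$. For $n=3$ it is equivalent to $\sec\ge 0$.

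### Previous results

Uniqueness of the Ricci flow is due to Hamilton [H1] on closed manifolds, and to Chen–Zhu [CZ] for complete flows of bounded curvature. Kotschwar [K] allowed quadratic curvature growth and a blow-up rate $t^{-\gamma}$ with $\gamma<1/2$, under additional hypotheses on the metrics and on volume growth. Lee [L] proved that two complete flows with the same initial metric agree if both satisfy $|\mathrm{Rm}|\le A/t$. Recent results for singular initial data [S1, S2] also assume scaling-invariant curvature bounds.

*Strong uniqueness* means uniqueness among all complete flows. It is known for the following initial data:

* all surfaces (Topping [T]);
* three-manifolds with bounded, nonnegative sectional curvature (Chen [Ch]);
* uniformly noncollapsed three-manifolds with $\mathrm{Ric}\ge0$, for a short time (Lee [L]);
* in every dimension, flat metrics and, for a short time, metrics with $\mathrm{Ric}\ge-K$ and $\inf\mathrm{inj}>0$ (Huang–Peng [HP1]).

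Huang and Peng [HP2] have also extended Perelman's pseudolocality theorem to arbitrary complete flows.

Cabezas-Rivas and Wilking [CW] proved short-time existence from every complete metric with $K^{\mathbb C}\ge0$. These metrics can collapse at infinity, and the flows can have unbounded curvature at every time, already for $n=3$ [CW, Theorem 4]. For $n\ge3$ the results above therefore leave uniqueness open, even among flows with $K^{\mathbb C}\ge0$.

### New results

**Theorem A.** *Let $(M,g_0)$ be complete with $K^{\mathbb C}\ge0$. Any two complete Ricci flows on $M\times[0,T]$ starting from $g_0$ coincide, and they have $K^{\mathbb C}\ge0$ at all times.*

For a flow with base point $p$, put $d_t(x)=\operatorname{dist}_{g(t)}(p,x)$. For a constant $A\ge1$, consider the following conditions on $M\times(0,T]$:

$$|\mathrm{Rm}|(x,t)\le \frac{A^2(1+d_t(x))^2}{t},\tag{Q}$$

$$\mathrm{inj}_{g(t)}(x)\ge\frac{\sqrt t}{A(1+d_t(x))}.\tag{I}$$

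**Theorem B.** *Let $g$ and $\bar g$ be complete Ricci flows on $M\times[0,T]$ with $g(0)=\bar g(0)$. Suppose that either*

*(a) $\bar g$ satisfies (Q) and (I), with no further assumption on $g$; or*

*(b) each of $g$ and $\bar g$ satisfies (Q).*

*Then $g=\bar g$.*

Part (b) extends Lee's theorem to quadratic curvature growth. Part (a) applies to every complete flow with $|\mathrm{Rm}|\le A/t$ and $\mathrm{inj}\ge\sqrt t/A$. It therefore gives strong uniqueness of the Simon–Topping flows from noncollapsed three-manifolds with $\mathrm{Ric}\ge-K$ [ST2], and of their higher-dimensional analogues [Lai].

Theorem A also removes the curvature bound from the trace Harnack inequality of Hamilton [H2] and Brendle [Br]. In [CW] this was done for the particular solution constructed there.

**Corollary C.** *Every complete Ricci flow on $[0,T]$ whose initial metric has $K^{\mathbb C}\ge0$ satisfies*

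$$\partial_t\mathrm{scal}+\frac{\mathrm{scal}}t+2\langle\nabla \mathrm{scal},V\rangle+2\mathrm{Ric}(V,V)\ge0\tag{H}$$

*for all $t\in(0,T]$ and all vectors $V$.*

### Method

Cook [Co] proved that product structures persist under flows with $|\mathrm{Rm}|\le\epsilon/t$, building on work of Kotschwar, Huang–Tam and Liu–Székelyhidi. Her idea is to encode the defect in a weighted PDE–ODE system that contains two derivatives of curvature, so that it closes pointwise. Infinite-order vanishing at $t=0$ then overcomes the nonintegrable coefficients.

We apply this idea to the difference of two flows, using difference tensors as in [K]. Since the second flow is uncontrolled, the system is available only on a region that shrinks in time. Related shrinking regions appear in [ST2, L]. We show that the difference decays exponentially with the depth inside this region. Pseudolocality then restores the bounds needed to continue. Conditions (Q) and (I) ensure that the boundary of the region cannot arrive from infinity in finite time.

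Section 3 proves Theorem B. Section 4 proves the estimates that give (Q) and (I) for the flows of [CW], and Section 5 deduces Theorem A and Corollary C. Section 6 proves the form of pseudolocality that we use.

## 2. Preliminaries

We write $\Box=\partial_t-\Delta$. Unless stated otherwise, $C$ depends only on $n$.

For a complete flow on $[0,T]$, the function $d_t(x)$ is locally Lipschitz and proper on $M\times[0,T]$. This holds because $g(t')\to g(t)$ smoothly on every closed $g(t)$-ball as $t'\to t$. We use two standard consequences of the second variation formula ([H3, §17], [P, Lemma 8.3]).

**(D1)** Suppose $|\mathrm{Rm}|\le\varrho^{-2}$ along a minimizing $g(t)$-geodesic from $p$ to $x\ne p$. Then $d$ has a smooth upper support function at $(x,t)$ which satisfies there
$$|\nabla d|=1,\qquad \partial_td\ge-C/\varrho,\qquad \Delta d\le C/d+C/\varrho .$$

**(D2)** Suppose $|\mathrm{Rm}|\le\varrho^{-2}$ on $B_t(p,\varrho)$. Then $\Box d\ge-C/\varrho$ outside this ball, in the barrier and distributional senses.

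Under (Q), integrating (D1) gives

$$1+d_s(x)\le(1+d_t(x))\,e^{CA(\sqrt t-\sqrt s)}\qquad(0\le s\le t).\tag{2.1}$$

Every complete flow satisfies $\mathrm{scal}\ge-n/(2t)$ by [Ch]. We also use Shi's local derivative estimates [H3, §13] and the following proposition.

**Proposition 2.1 (pseudolocality).** *There is $\eta=\eta(n)>0$ with the following property. Let $g(t)$, $t\in[0,S]$, be a complete Ricci flow with $\mathrm{scal}\ge-\rho^{-2}$. Suppose $y$ is the centre of a coordinate ball of Euclidean radius $\rho$ on which*
$$(1-\eta)g_{\rm Eucl}\le g(0)\le(1+\eta)g_{\rm Eucl},\qquad |\mathrm{Rm}_{g(0)}|\le\rho^{-2}.$$
*Then $|\mathrm{Rm}|(y,t)\le C\rho^{-2}$ for $t\le\min(S,\eta\rho^2)$.*

This follows from [HP2] and [Ch], and we do not claim it as new. We include a proof in Section 6 so that our results do not depend on recent preprints.

## 3. Proof of Theorem B

In this section $d$, balls and norms refer to $\bar g$ unless stated otherwise. We choose constants in the order $\theta$, $C_0$, $(\varepsilon,\delta,K)$, $K_1$, $L$, and all of them depend only on $n$. The parameter $R_0$ is any number sufficiently large in terms of $n,A,T$.

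### 3.1. The shrinking region

Define
$$R(t)=R_0e^{-2LA\sqrt t/\theta},\qquad r(t)=\frac{\theta\sqrt t}{AR(t)},\qquad \sigma=\sqrt{d^2+r^2},\qquad z=\frac{R-\sigma}{r}.$$
Let $\mathcal D=\{(x,t):0<t\le T,\ z\ge0\}$. Its closure in $M\times[0,T]$ is compact. For large $R_0$,

$$R'=-\frac Lr,\qquad 0<rr'=\frac{\theta^2}{2A^2R^2}+\frac{Lr}{R}\le\frac14 .\tag{3.1}$$

Fix $(x,t)\in\mathcal D$ and write $r=r(t)$ and $\varrho=r/\theta$. For large $R_0$ we have $\varrho\le1$ and $\varrho^2\le t/2$. By (2.1), on $B_t(x,\varrho)\times[t-\varrho^2,t]$,
$$1+d\le(2+R(t))e^{C\varrho/R(t)}\le2R(t).$$
Hence $|\overline{\mathrm{Rm}}|\le8\varrho^{-2}$ at these points, and also along the minimizing geodesics that join them to $p$. In case (a) we also have $\mathrm{inj}\ge\varrho/3$ at these points.

By Shi's estimates and (D1), we can fix $\theta$ small and $C_0$ so that on $B_t(x,r)\times[t-r^2,t]$,

$$|\bar\nabla^k\overline{\mathrm{Rm}}|\le r^{-2-k}\quad(0\le k\le4),\qquad d\le R(t)+C_0r,\tag{3.2}$$

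and $\mathrm{inj}\ge r$ in case (a). We may also assume $50\theta^2\le1$ and $n\theta^2\le1$. The second condition gives $\mathrm{scal}_g\ge-r^{-2}$ on $M\times[t-r^2,t]$.

### 3.2. The PDE–ODE system

Put
$$Z_k=\nabla^k\mathrm{Rm}_g,\quad \bar Z_k=\bar\nabla^k\overline{\mathrm{Rm}},\quad h=g-\bar g,\quad a=\nabla-\bar\nabla,\quad b=\bar\nabla a,$$
and define
$$X=\big(r^{2+k}(Z_k-\bar Z_k)\big)_{k=0,1,2},\qquad Y=(h,\ ra,\ r^2b).$$

The Ricci flow equation determines all time derivatives of a solution at $t=0$ from its initial metric. So $h$ and its spatial derivatives vanish to infinite order at $t=0$. By compactness,

$$|X|+|Y|=O(t^N)\quad\text{on }\mathcal D,\text{ for every }N.\tag{3.3}$$

We need no control of the constants in (3.3).

Given $K\ge1$, call a point of $\mathcal D$ **good** if $|Y|\le\frac12$ and $r^{2+k}|Z_k|\le K$ for $0\le k\le4$ at that point.

**Lemma 3.1.** *There is $K_1=K_1(n,K)\ge1$ such that at every good point $|X|^2,|Y|^2\le K_1$ and*
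$$(\partial_t-\bar\Delta)|X|^2\le \frac{K_1}{r^2}\big(|X|^2+|Y|^2\big),\qquad \partial_t|Y|^2\le \frac{K_1}{r^2}\big(|X|^2+|Y|^2\big).$$

*Proof.* Rescale parabolically so that $r=1$ at the time considered. By (3.1), differentiating the weights produces only terms of the allowed size. By (3.2), the same is true of differentiating the norms.

For any tensor $Z$,
$$\bar\nabla^2Z-\nabla^2Z=a*\nabla Z+b*Z+a*a*Z .$$
Also $|g^{-1}-\bar g^{-1}|\le C|h|$. Hence $|(\Delta-\bar\Delta)Z_k|\le C(n,K)|Y|$ for $k\le2$.

Each flow satisfies $\partial_tZ_k=\Delta Z_k+\sum_{i+j=k}Z_i*Z_j$, with contractions taken in its own metric. Subtracting the two equations gives
$$|(\partial_t-\bar\Delta)(Z_k-\bar Z_k)|\le C(n,K)(|X|+|Y|)\qquad(k\le2).$$

Write the evolution of the Christoffel symbols as $\partial_t\Gamma=P_g(Z_1)$, where $P_g$ is a universal linear combination of contractions with $g^{-1}$. Then

$$\begin{aligned}\partial_th&=-2(\mathrm{Ric}_g-\mathrm{Ric}_{\bar g}),\\ \partial_ta&=P_g(Z_1)-P_{\bar g}(\bar Z_1),\\ \partial_tb&=P_g(Z_2)-P_{\bar g}(\bar Z_2)+a*P_g(Z_1)+a*P_{\bar g}(\bar Z_1).\end{aligned}\tag{3.4}$$

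Each right-hand side is bounded by $C(n,K)(|X|+|Y|)$. The lemma follows. ∎

### 3.3. Restoring the bounds

**Lemma 3.2.** *There are $\varepsilon,\delta\in(0,\frac12)$ and $K\ge1$, depending only on $n$, with the following property. Let $(x,t)\in\mathcal D$ and $r=r(t)$. Suppose $|X|+|Y|\le\varepsilon$ on*
$$E=\{(y,s):\ t-r^2\le s\le t-\delta r^2,\ \ d_s(y)\le R(t)+C_0r\}.$$
*Then $(x,t)$ is good.*

*Proof.* Let $s_0=t-\delta r^2$. By (3.1), $r(s)\ge r/2$ on $[t-r^2,t]$. By (3.2), $E$ contains $B_t(x,r)\times[t-r^2,s_0]$. On this cylinder we therefore have $|h|\le\varepsilon$ and $|\mathrm{Rm}_g|_g\le Cr^{-2}$.

We claim that for all sufficiently small $\varepsilon$ and $\delta$,

$$|\mathrm{Rm}_g|_g\le Cr^{-2}\quad\text{on }B_t(x,r/2)\times[t-r^2,t],\tag{3.5}$$

with $C$ independent of $\varepsilon$ and $\delta$. Fix $y\in B_t(x,r/2)$. Only the times in $[s_0,t]$ remain to be treated.

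*Case (a).* Take $\bar g(s_0)$-normal coordinates at $y$ of radius $\rho=c(n)r$. If $c(n)$ and $\varepsilon$ are small, then $g(s_0)$ satisfies the hypotheses of Proposition 2.1 in this chart. This gives (3.5) whenever $\delta\le\eta c(n)^2$.

*Case (b).* Let $\gamma$ be a minimizing $\bar g(s_0)$-geodesic from $p$ to $y$. Then $\gamma\times\{s_0\}\subset E$, so the $g(s_0)$-length of $\gamma$ is at most $3R(t)$. As long as its $g(s)$-length is at most $4R(t)$, condition (Q) for $g$ gives $|\mathrm{Rm}_g|_g\le50\theta^2r^{-2}\le r^{-2}$ along $\gamma$. During that time the length grows by a factor at most $e^{C\delta}<4/3$. So the bound persists up to time $t$, which proves (3.5).

By (3.5), the metrics $g$ and $\bar g$ are uniformly equivalent on that cylinder. Shi's estimates give
$$r^{2+k}|Z_k|(x,s)\le K(n)\qquad\text{for }k\le4\text{ and }s\in[t-r^2/2,t].$$
Now integrate (3.4) at $x$ from $s_0$ to $t$, first for $h$ and $a$ and then for $b$. This gives $|Y|(x,t)\le C(\varepsilon+\delta)$, which is at most $\frac12$ for small $\varepsilon$ and $\delta$. ∎

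Fix these $\varepsilon,\delta,K$, and the corresponding $K_1$.

### 3.4. A local maximum principle

**Lemma 3.3.** *Let $L\ge L(n)$. If all points of $\mathcal D\cap\{t<t_*\}$ are good, then on this set*
$$\max(|X|^2,|Y|^2)\le K_1e^{-z}.$$

*Proof.* At a point of $\mathcal D$, replace $d$ by the upper support function from (D1), with $\varrho=r$. Since $r'>0$ and $\sigma\ge\max(d,r)$, we obtain
$$\partial_t\sigma\ge-C/r,\qquad|\bar\nabla\sigma|\le1,\qquad\bar\Delta\sigma\le C/r .$$
At $x=p$ these inequalities hold directly, because $d^2$ is smooth there. So $\Phi=e^{-z}$ has an upper support function satisfying
$$\frac{\partial_t\Phi}{\Phi}=\frac{\partial_t\sigma+L/r}{r}+z\frac{r'}r\ge\frac{L-C}{r^2},\qquad \frac{\bar\Delta\Phi}\Phi\le\frac C{r^2}.$$

Take $L\ge2C+3K_1$, $N\ge3K_1A^2R_0^2/\theta^2$ and $\mu>0$. Then $N/t\ge3K_1r^{-2}$. Hence $\Psi=K_1\Phi+\mu t^N$ satisfies, in the same sense, both

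$$\partial_t\Psi\ge3K_1r^{-2}\Psi\qquad\text{and}\qquad(\partial_t-\bar\Delta)\Psi\ge3K_1r^{-2}\Psi .\tag{3.6}$$

The strict inequality $\max(|X|^2,|Y|^2)<\Psi$ holds for small $t$ by (3.3). It holds on $\{z=0\}$ by Lemma 3.1. Suppose it first fails at a time less than $t_*$, necessarily at a point with $z>0$.

If $|X|^2=\Psi$ at that point, then
$$(\partial_t-\bar\Delta)\Psi\le(\partial_t-\bar\Delta)|X|^2\le2K_1r^{-2}\Psi.$$
If $|Y|^2=\Psi$ at that point, then
$$\partial_t\Psi\le\partial_t|Y|^2\le2K_1r^{-2}\Psi.$$
Both contradict (3.6). Letting $\mu\to0$ proves the lemma. ∎

### 3.5. Conclusion

Enlarge $L$ so that $2\sqrt{K_1}\,e^{-(L\delta-C_0-1)/2}\le\varepsilon$. Let $t_*\le T$ be maximal such that all points of $\mathcal D\cap\{t<t_*\}$ are good. Then $t_*>0$, because $\mathcal D$ is relatively compact, $h(0)=0$, and $r(t)\to0$ as $t\to0$.

Suppose $t_*<T$. Take $(x,t)\in\mathcal D$ with $t_*\le t<t_*+\delta r(t_*)^2$, and let $E$ be as in Lemma 3.2. Every $(y,s)\in E$ has $s<t_*$. By (3.1),
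$$R(s)\ge R(t)+L\delta\, r(t),\qquad\text{while}\qquad \sigma(y,s)\le R(t)+(C_0+1)r(t).$$
Thus $z(y,s)\ge L\delta-C_0-1>0$. Lemma 3.3 gives $|X|+|Y|\le\varepsilon$ on $E$, and Lemma 3.2 shows that $(x,t)$ is good. This contradicts the maximality of $t_*$.

Hence $t_*=T$, and $|g-\bar g|^2\le K_1e^{-z}$ on $\mathcal D$. Fix $(x,t)$ with $t>0$ and let $R_0\to\infty$. Then $z(x,t)\to\infty$, so $g=\bar g$ at $(x,t)$. This proves Theorem B. ∎

## 4. Two estimates for nonnegatively curved flows

In this section constants may depend on the flow. Since $\mathrm{Ric}\ge0$, distances are nonincreasing in time.

The first estimate adapts Perelman's gradient estimate for the reduced distance [P, §7.2].

**Proposition 4.1.** *A complete Ricci flow on $[0,T]$ with $\sec\ge0$ that satisfies (H) also satisfies (Q) on $(0,t_1]$, for every $t_1<T$.*

*Proof.* Define
$$\Lambda(x)=\inf_\gamma\int_{t_1}^Te(s)\,ds,\qquad e(s)=\mathrm{scal}(\gamma(s),s)+|\gamma'(s)|^2_{g(s)},$$
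where $\gamma(t_1)=x$ and $\gamma(T)=p$. Since $\mathrm{scal}\ge0$ and $g(s)\ge g(T)$, curves of bounded action stay in a compact set. So smooth minimizers exist, and $\Lambda$ is locally Lipschitz.

A minimizer satisfies $2\nabla_{\gamma'}\gamma'=\nabla\mathrm{scal}+4\mathrm{Ric}(\gamma')$. By (H),
$$e'=\partial_s\mathrm{scal}+2\langle\nabla\mathrm{scal},\gamma'\rangle+2\mathrm{Ric}(\gamma',\gamma')\ge-\frac{\mathrm{scal}}s\ge-\frac es .$$
Thus $s\,e(s)$ is nondecreasing, and $\Lambda(x)\ge t_1\log(T/t_1)\,e(t_1)$.

Where $\Lambda$ is differentiable, $\nabla\Lambda=-2\gamma'(t_1)$. Therefore, almost everywhere,
$$\mathrm{scal}(\cdot,t_1)+\tfrac14|\nabla\Lambda|^2_{g(t_1)}\le C\Lambda .$$
It follows that $\sqrt{1+\Lambda}$ is globally Lipschitz for $g(t_1)$, and then that $\mathrm{scal}(\cdot,t_1)\le C(1+d_{t_1})^2$.

Taking $V=0$ in (H) shows that $t\,\mathrm{scal}(x,t)$ is nondecreasing. So for $t\le t_1$,
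$$t\,\mathrm{scal}(x,t)\le C(1+d_{t_1}(x))^2\le C(1+d_t(x))^2.$$
Finally, $\sec\ge0$ implies $|\mathrm{Rm}|\le C(n)\,\mathrm{scal}$. ∎

Volume comparison alone loses powers of $d$ in the injectivity radius and does not give (I). We use instead a weighted version of the classical shortest-loop argument on convex sets.

**Proposition 4.2.** *Let $g(t)$, $t\in[0,T]$, be a complete noncompact Ricci flow with $\sec\ge0$ that satisfies (Q). Then (I) holds on some interval $(0,T_1]$, after increasing $A$.*

*Proof.* **Step 1: an almost convex exhaustion.** Define
$$G_t(x)=\frac1{100}\sup_{y\in M}\Big(0.99\,d_t(y)^2-\operatorname{dist}_t(x,y)^2\Big).$$
Taking $y=x$ gives $G_t\ge0$. The inequality $\operatorname{dist}_t(x,y)\ge|d_t(y)-d_t(x)|$ gives $G_t\le d_t^2$. It also shows that only points with $d_t(y)\le200\,d_t(x)$ matter, so $G_t$ is locally Lipschitz.

By Toponogov's theorem, $\operatorname{dist}_t(c(s),y)^2-s^2$ is concave along every unit-speed geodesic $c$. Hence

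$$s\mapsto G_t(c(s))+s^2/100\quad\text{is convex.}\tag{4.1}$$

We claim that there are $R_1\ge1$ and $0<T_1\le\min(1,T)$ such that

$$G_t(x)\ge\tfrac12d_t(x)^2\qquad\text{if }t\le T_1\text{ and }d_t(x)\ge R_1.\tag{4.2}$$

If $\rho=d_0(x)$ is large enough, there is a $g(0)$-ray $c$ from $p$ with $\operatorname{dist}_0(x,c(\rho))\le\rho/10$. Indeed, for any sequence $x_i\to\infty$, minimizing segments from $p$ to $x_i$ subconverge to a ray $c$. Hinge comparison then gives $\operatorname{dist}_0(x_i,c(d_0(x_i)))=o(d_0(x_i))$.

Put $y=c(100\rho)$. Then $\operatorname{dist}_t(x,y)\le99.1\rho$. By (2.1), $d_t(y)\ge99.9\rho$ whenever $\rho\ge1$ and $t\le T_1$, for a suitable $T_1$. Since $0.99\cdot99.9^2-99.1^2>50$ and $\rho\ge d_t(x)$, this proves (4.2).

**Step 2: a weighted minimum.** Fix $t\in(0,T_1]$ and drop it from the notation. For $N>0$ put
$$\psi(u)=\tfrac12\log(1+u)-\log(1-u/N).$$
The set $\{G<N\}$ is bounded by (4.2). So the continuous function
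$$W=\min(\mathrm{inj},1)\,e^{\psi(G)}$$
attains its minimum on this set, at some point $x$.

It suffices to show that $W(x)\ge c\sqrt t$ with $c>0$ independent of $t$ and $N$. Letting $N\to\infty$ then gives $\mathrm{inj}\ge c\sqrt t/\sqrt{1+G}\ge c\sqrt t/(1+d)$ everywhere.

Write $d=d(x)$ and $\lambda=\sqrt t/(2A(1+d))\le\frac12$. If $d\le R_1$, the desired bound follows from compactness. If $d>R_1$ and $\mathrm{inj}(x)\ge\lambda$, it follows from $1+G(x)\ge1+d^2/2\ge(1+d)^2/3$.

**Step 3: the remaining case is impossible.** Suppose $d>R_1$ and $\mathrm{inj}(x)<\lambda$. By (Q), $\sec\le\lambda^{-2}$ on $B(x,1)$. So geodesics from $x$ of length at most $2\lambda$ have no conjugate points. By Klingenberg's lemma, there is a unit-speed geodesic loop $\gamma$ at $x$ of length $\ell=2\,\mathrm{inj}(x)$.

The implicit function theorem gives geodesic loops at all $y$ near $x$, with smoothly varying length $\ell(y)\ge2\,\mathrm{inj}(y)$. The first variation formula gives $\nabla\ell(x)=-v$, where $v=\gamma'(0)-\gamma'(\ell)$.

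The function $\log\ell(y)+\psi(G(y))$ has a local minimum at $x$. The one-sided directional derivatives of $G$ exist by (4.1), and therefore satisfy

$$D_wG\ge\langle\xi,w\rangle\quad\text{for all }w\in T_xM,\qquad\text{where }\ \xi=\frac{v}{\ell\,\psi'(G(x))}.\tag{4.3}$$

Apply (4.1) to the loop in each of its two directions. This gives $D_wG\le\ell/100$ for $w=\gamma'(0)$ and for $w=-\gamma'(\ell)$. Adding these and using (4.3), we find
$$\ell\,\psi'(G(x))\,|\xi|^2=\langle\xi,v\rangle\le\ell/50.$$
Since $\psi'(G)\ge1/(2(1+G))$ and $G(x)\le d^2$, it follows that $|\xi|\le\frac15\sqrt{1+d^2}$.

Now apply (4.1) and (4.3) along a minimizing geodesic from $x$ to $p$, where $G(p)=0$. Together with (4.2) and $d\ge1$, this yields
$$\frac{d^2}2\le G(x)\le\frac{d^2}{100}+|\xi|\,d\le\Big(\frac1{100}+\frac{\sqrt2}5\Big)d^2 .$$
This is a contradiction. ∎

## 5. Proofs of Theorem A and Corollary C

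We use two results of Cabezas-Rivas and Wilking.

**(CW1)** [CW, Theorem 1, its proof, and the remark following it]. Every complete noncompact metric with $K^{\mathbb C}\ge0$ is the initial metric of a complete short-time Ricci flow that has $K^{\mathbb C}\ge0$ and satisfies (H). If $M$ is simply connected, this flow is, for $t>0$, a smooth pointed limit of closed flows with $K^{\mathbb C}\ge0$.

**(CW2)** [CW, Corollary 5 and §4.2]. Suppose a closed flow with $K^{\mathbb C}\ge0$ has $\operatorname{vol}B_{t_1}(p,1)\ge v$. Then it extends to $t_2=t_1+\tau(n,v)$. At time $t_2$ it satisfies $\operatorname{vol}B_{t_2}(p,1)\ge v/2$, and $|\mathrm{Rm}|\le C(n,v,D)$ on $B_{t_2}(p,D)$ for every $D$.

The estimates in [CW, §4.2] are written for the approximating sequence used there, but their proofs use only the hypotheses just stated. We need (CW2) only for Corollary C.

**Proof of Theorem A.** The compact case is classical, so let $M$ be noncompact. Let $g_1,g_2$ be complete flows from $g_0$. Let $t_0$ be the supremum of those $t$ such that on $[0,t]$ the two flows agree and have $K^{\mathbb C}\ge0$. By continuity, both properties hold at $t_0$.

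Suppose $t_0<T$. Let $\bar g$ be the flow given by (CW1) from the complete metric $g_1(t_0)$. By Propositions 4.1 and 4.2, it satisfies (Q) and (I) for a short time. Theorem B(a) gives
$$g_1(t_0+t)=\bar g(t)=g_2(t_0+t)$$
for small $t$. This contradicts the definition of $t_0$. ∎

**Proof of Corollary C.** By passing to the universal cover, we may assume that $M$ is simply connected. Closed flows with $K^{\mathbb C}\ge0$ satisfy (H) by [Br], so we may also assume that $M$ is noncompact.

Call $t_1\in(0,T]$ *admissible* if $g|_{(0,t_1]}$ is a smooth pointed limit of closed flows on $(0,t_1]$ with $K^{\mathbb C}\ge0$. Since (H) passes to such limits, it suffices to show that $T$ is admissible. Small times are admissible by (CW1) and Theorem A.

Choose $v>0$ with $\operatorname{vol}B_t(p,1)\ge2v$ for all $t\in[0,T]$, and let $t_1$ be admissible. By (CW2), the approximating flows extend to $t_2=t_1+\tau(n,v)$. By (CW2) and (H), they satisfy $|\mathrm{Rm}|\le C_D/t$ on $B_{t_2}(p,D)\times(0,t_2]$, uniformly along the sequence.

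Hamilton's compactness theorem, applied with reference time $t_2$, gives a limit flow on $(0,t_2]$. This limit is complete at $t_2$. It is then complete at all earlier times, since $\mathrm{Ric}\ge0$.

Complete pointed limits are unique, so we may identify the limit with $g$ on $(0,t_1]$. By Theorem A it agrees with $g$ up to time $\min(t_2,T)$, which is therefore admissible. Finitely many such steps reach $T$. ∎

## 6. Proof of Proposition 2.1

We combine the test vector fields of Huang–Peng [HP1] with the pointed Nash entropy arguments of Hein–Naber [HN] and Bamler [Ba]. He and Yan [HY] also derive pseudolocality from the Nash entropy.

### 6.1. Heat kernels

Consider a complete flow with $\mathrm{scal}\ge-1$ on a compact time interval of length at most $1$. By (D2), there are cutoffs $\chi_j=\chi(d/j)$ which are compactly supported in space-time, increase to $1$, and satisfy
$$\Box\chi_j\le o(1),\qquad|\nabla\chi_j|^2\le o(1)\chi_j$$
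uniformly as $j\to\infty$. Applying the maximum principle to $\chi_jw$ gives Chen's principle [Ch]:

**(M1)** If $w$ is initially bounded above, and $\Box w\le-cw^2$ wherever $w$ is large, for some $c>0$, then $w$ is bounded above.

By (D1) and (D2), $\sqrt{1+d^2}+C't$ is a proper supersolution for large $C'$. So bounded subsolutions obey the maximum principle, and the minimal heat kernel $H(x,t;y,s)$ has mass one in $y$. Fix $(x,t)$ and write
$$\tau=t-s,\qquad d\nu_s=H(x,t;\cdot,s)\,dV_s=(4\pi\tau)^{-n/2}e^{-f}dV_s .$$
Comparison with Dirichlet heat kernels gives:

**(M2)** If $\Box w\ge0$ and $w$ is bounded below, then $w(x,t)\ge\int w\,d\nu_s$.

In particular, $\mathrm{scal}\in L^1(\nu_s)$.

**Lemma 6.1.** *We have*
$$\int(|\nabla f|^2+\mathrm{scal})\,d\nu_s\le\frac n{2\tau},\qquad \operatorname{Var}_{\nu_s}(f)\le n+2.$$
*Moreover, $\mathcal N(\tau)=\int f\,d\nu_s-\frac n2$ is nonincreasing in $\tau$.*

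*Proof.* **The first inequality.** Start from a compactly supported vector field at time $s$. Dirichlet exhaustion gives a bounded solution of $\partial_tV=\Delta V+\mathrm{Ric}(V)$. It satisfies
$$\Box|V|^2=-2|\nabla V|^2,\qquad\Box\operatorname{div}V=2\langle\mathrm{Ric},\nabla V\rangle .$$
For $c>0$, the function $w=-\operatorname{div}V-c\,\mathrm{scal}+c^{-1}|V|^2$ satisfies
$$\Box w\le-c|\mathrm{Ric}|^2-c^{-1}|\nabla V|^2.$$
So (M1) gives $\operatorname{div}V\ge-c\,\mathrm{scal}-C'$ for some constant $C'$.

Let $\tau$ denote the time remaining until $t$, and put
$$q=\tau^2\mathrm{scal}+2\tau\operatorname{div}V-|V|^2-\tfrac n2\tau .$$
A direct computation gives $\Box q=2|\tau\mathrm{Ric}+\nabla V-\frac12g|^2$. Thus $q+c^2\mathrm{scal}$ is a supersolution. It is bounded below, because it is at least $(\tau-c)^2\mathrm{scal}$ minus a constant.

Apply (M2) and let $c\to0$. This gives $\int q\,d\nu_s\le q(x,t)\le0$. Now choose $V(s)=\tau\zeta\nabla f$ for a smooth cutoff $0\le\zeta\le1$. Integration by parts gives
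$$\int\big(\mathrm{scal}+(2\zeta-\zeta^2)|\nabla f|^2\big)d\nu_s\le\frac n{2\tau}.$$
Let $\zeta\uparrow1$.

**The variance.** Let $\phi\in C_c^\infty(M)$. Let $u$ and $U$ be the bounded solutions of the heat equation with values $\phi$ and $|\nabla\phi|^2$ at time $s$. We have
$$\Box\big[(u^2+8\sup\phi^2)|\nabla u|^2\big]\le-|\nabla u|^4,$$
so $|\nabla u|$ is bounded by (M1). Since $\Box|\nabla u|^2\le0$, it follows that $|\nabla u|^2\le U$.

Hence $u^2+2(t'-s)U$ is a supersolution in the time variable $t'$. By (M2),
$$\operatorname{Var}_{\nu_s}(\phi)\le2\tau\int|\nabla\phi|^2d\nu_s.$$
Cutoff and truncation extend this inequality to $\phi=f$. So $f\in L^2(\nu_s)$ and $\operatorname{Var}(f)\le n+2\tau\le n+2$.

**Monotonicity.** Put $\varphi=-\log H$, and let $\beta$ be bounded together with its first two derivatives. Then
$$(\partial_s+\Delta-\mathrm{scal})(\beta(\varphi)H)=\big[\beta''|\nabla f|^2-\beta'(|\nabla f|^2+\mathrm{scal})\big]H .$$
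Test this equation against $\chi_j$ on $[s_1,s_2]$, where $s_2<t$. The cutoff error is $\iint\beta(\varphi)H\,\Box\chi_j$.

Conservation of mass gives $\iint H\,\Box\chi_j\to0$. Since $\Box\chi_j\le o(1)$, the total variation $\iint H\,|\Box\chi_j|$ also tends to zero. So the cutoff error vanishes in the limit.

Now take $\beta(\varphi)=k\tanh(\varphi/k)$ and let $k\to\infty$. Dominated convergence gives
$$\int\varphi\,d\nu_{s_1}-\int\varphi\,d\nu_{s_2}=\int_{s_1}^{s_2}\!\!\int(|\nabla f|^2+\mathrm{scal})\,d\nu_s\,ds\le\frac n2\log\frac{t-s_1}{t-s_2}.$$
This is the claimed monotonicity. ∎

### 6.2. The curvature estimate

We first show that, if $\eta$ is small, the hypotheses of Proposition 2.1 imply

$$|\mathrm{Rm}|<1/t\quad\text{on }\overline{B_t(y,\sqrt t)}\qquad\text{for }0<t\le\min(S,\eta\rho^2).\tag{6.1}$$

Suppose not, and take counterexamples with $\eta_i\to0$. Rescale so that the first time of failure is $1$. Then $\rho_i\to\infty$. Distances $d$ are now measured from $y$.

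**Point selection.** Put $\Lambda_i=\sqrt{\rho_i}$, and start from a point of failure at time $1$. Given $(x,t)$ with $Q=|\mathrm{Rm}|(x,t)$, move to a point $(x',t')$ with
$$|\mathrm{Rm}|(x',t')>4Q,\qquad t-\tfrac1{4Q}\le t'\le t,\qquad d_{t'}(x')\le d_t(x)+\Lambda_iQ^{-1/2},$$
if one exists. All the points chosen have $t\ge2/3$ and $d\le1+2\Lambda_i$. By compactness the process stops, at a point $(x_i,t_i)$ with curvature $Q_i\ge1$. By (D1), for large $i$,

$$|\mathrm{Rm}|\le4Q_i\quad\text{on }B_{t_i}\big(x_i,\tfrac12\Lambda_iQ_i^{-1/2}\big)\times\big[t_i-\tfrac1{4Q_i},t_i\big].\tag{6.2}$$

**The entropy is almost nonnegative.** Base the heat kernel at $(x_i,t_i)$. Let $\chi$ be nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since (6.1) holds before time $1$, (D2) gives
$$\Box\,\chi\big(8(d+C\sqrt t)/\rho_i\big)\le C\rho_i^{-2}.$$
By (M2), $\nu_0(B_0(y,\rho_i/4))\to1$.

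Choose a cutoff $0\le\zeta\le1$ supported in the chart, equal to $1$ on this ball, with $|\nabla\zeta|\le C/\rho_i$. Put $w=\zeta\sqrt H$ at time $0$. Then $m=\int w^2\to1$.

The chart satisfies the Euclidean isoperimetric inequality up to a factor $1+o(1)$. Symmetrization and the Euclidean logarithmic Sobolev inequality therefore give
$$\int w^2\log w^2-m\log m\le(1+o(1))\,4t_i\int|\nabla w|^2-m\Big(n+\frac n2\log4\pi t_i\Big).$$
By Lemma 6.1 and $\mathrm{scal}\ge-\rho_i^{-2}$, we have $4t_i\int|\nabla w|^2\le n/2+o(1)$. It follows that $\int\zeta^2f\,d\nu_0\ge n/2-o(1)$.

The variance bound gives $\int\zeta^2f\,d\nu_0=m\int f\,d\nu_0+o(1)$. So $\mathcal N(t_i)\ge-o(1)$, and by monotonicity

$$\mathcal N(\tau)\ge-o(1)\qquad\text{for all }\tau\le t_i.\tag{6.3}$$

**Blow-up.** Rescale by $Q_i$ and shift $t_i$ to $0$. By (6.2), the same cutoff argument centred at $x_i$ gives $\nu_{-1/8}(B_{-1/8}(x_i,D))\ge3/4$ for some $D=D(n)$. By (6.3) and Chebyshev's inequality, $f\ge-C$ on a set of $\nu_{-1/8}$-measure at least $3/4$. On that set $H\le C$. Hence these balls have volume bounded below.

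By the Cheeger–Gromov–Taylor injectivity radius estimate and Hamilton's compactness theorem, a subsequence converges to a complete flow on $(-\frac14,0]$. The limit has $|\mathrm{Rm}|\le4$ and $|\mathrm{Rm}|(x_\infty,0)=1$.

Comparison with Dirichlet kernels gives $\liminf H_i\ge H_\infty$. All these kernels have mass one, so they converge in $L^1$ on each negative time slice. The laws of $f_i$ therefore converge weakly. Their variances are bounded, so their means converge too. By (6.3), $\mathcal N_\infty\ge0$.

On a complete flow of bounded curvature, $\mathcal N(\tau)$ is the average over $(0,\tau)$ of Perelman's entropy $\mathcal W\le0$ of the conjugate heat kernel [P, CTY, HN]. Thus $\mathcal W\equiv0$, and the limit is a shrinking soliton with singular time $0$. Its curvature stays bounded as $t\uparrow0$, so it is flat. This contradiction proves (6.1).

**End of the proof.** Apply (6.1), with radius $\rho/2$, at every point of the concentric coordinate ball of radius $\rho/2$. After decreasing $\eta$, we obtain $|\mathrm{Rm}|\le1/t$ on that ball for $t\le\min(S,\eta\rho^2)$. By the shrinking balls lemma [ST1, Corollary 3.3], that ball contains $B_t(y,\rho/8)$ for these times.

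Chen's local estimate [Ch, §3] states that if $|\mathrm{Rm}|\le1/t$ on the relatively compact balls $B_t(y,\rho')$, and $|\mathrm{Rm}|\le\rho'^{-2}$ on $B_0(y,\rho')$ initially, then $|\mathrm{Rm}|(y,t)\le C\rho'^{-2}$. Taking $\rho'=\rho/8$ proves Proposition 2.1. ∎
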